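\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddt}{\frac{\dd}{\dd t}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\oo}{\omega_\eps}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Absence of turbulence for an open set of forces]{Absence of turbulence for the two-dimensional Navier--Stokes equations with an open set of forces}
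\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations in a disk, with the free boundary condition and a time-independent force. We exhibit an open set of forces for which, at every viscosity, all solutions converge exponentially to a single stationary flow. No symmetry is imposed on the force or on the data. For the larger open set of forces with positive circulation around the center, we show that at small viscosity there is a stationary flow whose basin of attraction has a fixed relative size. In this geometry, therefore, Kolmogorov's conjectures on the growth of the dimension of attractors fail on open sets of forces. The proof combines enhanced dissipation and a bootstrap argument with a Lyapunov functional built from rearrangements.
\end{abstract}

\keywords{Navier--Stokes equations, global attractor, Grashof number, enhanced dissipation, rearrangement}
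\subjclass[2020]{35Q30, 35B41, 76D05, 76E30}

\maketitle

\section{Introduction}\label{s:intro}

This article is concerned with the long-time behavior of a viscous incompressible fluid in the unit disk $D\subset\R^2$, driven by a time-independent force $f$:
\begin{equation*}
\pa_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \dv u=0,\qquad u\cdot n=\curl u=0\ \text{ on }\pa D .
\end{equation*}
The boundary condition is the free condition of Lions \cite{Lions}. We work with the vorticity $\omega=\curl u$ and with $g=\curl f$, which satisfy
\begin{equation}\label{eq:NS}
\pa_t\omega+K[\omega]\cdot\nabla\omega=\nu\Delta\omega+g,\qquad \omega|_{\pa D}=0 .
\end{equation}
Here $K[\omega]=(\pa_2\psi,-\pa_1\psi)$, where $\psi=(-\Delta)^{-1}\omega$ is the stream function vanishing on $\pa D$. For each $\nu>0$ this equation has a global attractor of finite dimension \cite{CFT,Ilyin}.

In his seminar of 1958--59, Kolmogorov conjectured that attractors become more and more complicated as the viscosity tends to zero. As reported by Arnold \cite{Arnold,AK}, the weak form of the conjecture asks that the largest dimension of an attractor grow without bound, and the strong form asks the same of the smallest one. Lower bounds on the dimension are known for specially designed forces \cite{BV,Liu}. It has also long been known that some forces are exceptions. On a torus, the flow driven by a first eigenfunction of the Stokes operator is stable at every viscosity, and in fact attracts all solutions \cite{MS,Yud,Mar1}. Marchioro called this the \emph{absence of turbulence}. In \cite{Mar2} he found a further family of forces with a stationary state that is locally attracting, uniformly in the Reynolds number. Trivial attractors also arise when an independent parameter, such as a rotation rate or a mean velocity, is taken large compared with the Grashof number \cite{AW,CMTZ}.

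These results leave open whether the exceptions are negligible, in which case the conjectures could still hold for a generic force. We address the following question: \emph{can the global attractor be a single point, for all viscosities, for every force in an open set?} To the best of our knowledge, no such set was known in any geometry. We show that the answer is yes for \eqref{eq:NS}.

The laminar flow has size $\nu^{-1}$. Writing the solution of \eqref{eq:NS} as $\nu^{-1}\omega(t/\nu,x)$, we obtain the equivalent equation
\begin{equation}\label{eq:NSe}
\pa_t\omega+K[\omega]\cdot\nabla\omega=\eps(\Delta\omega+g),\qquad \eps=\nu^2 .
\end{equation}
The difficulty is visible in this form. A change of size $\delta$ in the force may displace the solution by $O(\delta)$, and thereby create a strain of size $\delta$, while the dissipation has strength $\eps$. An energy estimate thus tolerates only $\delta\lesssim\eps$, and this neighborhood shrinks to a point as $\nu\to0$.

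Our starting point is the strategy used by Coti Zelati, Dolce, Feng and Mazzucato \cite{CZDFM} for the Kuramoto--Sivashinsky equation with a strong shear, which in turn goes back to Bedrossian and He \cite{BH}; see \cite{KW,FFHMQ} for recent developments. One splits the solution into its component in the kernel of the transport operator and the remainder. The first obeys a one-dimensional equation, the second is subject to enhanced dissipation \cite{CKRZ}, and a bootstrap argument couples the two. In those works the shear is prescribed, and its amplitude is chosen after the initial datum. In our problem the shear is the differential rotation that the force itself builds up. It is of the same size as the perturbations we must handle, and there is no amplitude left to choose.

In polar coordinates $(r,\theta)$, we write
\begin{equation*}
\av{g}(r)=\frac1{2\pi}\int_0^{2\pi}g(r,\theta)\,\dd\theta,\qquad g_{\neq}=g-\av g .
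\end{equation*}
To $g\in C^2(\overline D)$ we associate the radial functions
\begin{equation}\label{eq:profile}
b(r)=\int_0^1\av g(rs)\,s\,\dd s,\qquad \Omega=(-\Delta)^{-1}\av g,\qquad V(r)=\int_0^1\Omega(rs)\,s\,\dd s .
\end{equation}
Then $\Omega'=-rb$, and $K[\Omega]\cdot\nabla=V\pa_\theta$, so that $V$ is the angular velocity of the vortex $\Omega$. The quantity $2\pi r^2b(r)$ is the circulation of $f$ along the circle of radius $r$. We set
\begin{equation*}
\cG=\{g\in C^2(\overline D):\ b>0\text{ on }[0,1]\}.
\end{equation*}
This set is open, it contains every positive $g$, and it places no restriction on $g_{\neq}$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $g_0\in C^2(\overline D)$ be radial, nonincreasing in $r$, nonnegative and not identically zero. There exist $\delta,c,C>0$ with the following property. If $\norm{g-g_0}_{C^2}\le\delta$, then for every $\nu>0$ equation \eqref{eq:NS} has exactly one stationary solution $\omega^\nu$, and every solution with datum in $L^2(D)$ satisfies
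\begin{equation}\label{eq:decay}
\norm{\omega(t)-\omega^\nu}_{L^2}\le C\e^{-c\nu t}\norm{\omega(0)-\omega^\nu}_{L^2},\qquad t\ge0 .
\end{equation}
In particular, the global attractor is a single point for all $\nu>0$.
\end{theorem}

The constants depend neither on the viscosity nor on the initial datum. Since multiplying $g$ by a positive constant amounts to changing $\nu$, the case $g_0=1$ has the following consequence: given \emph{any} $f\in C^3(\overline D)$, the force $f+Ax^\perp$ has a trivial attractor at all viscosities once $A\ge A_0(f)$. A local version of the theorem holds on all of $\cG$.

\begin{theorem}\label{t:local}
Let $g_0\in\cG$. There exist $\delta,\rho,\nu_0,c,C>0$ with the following property. If $\norm{g-g_0}_{C^2}\le\delta$ and $0<\nu\le\nu_0$, then \eqref{eq:NS} has a stationary solution $\omega^\nu$ with $\norm{\omega^\nu-\nu^{-1}\Omega}_{L^2}\le C\nu$, and \eqref{eq:decay} holds for every solution with $\norm{\omega(0)-\omega^\nu}_{L^2}\le\rho\,\nu^{-1}$.
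\end{theorem}

Thus the weak form of Kolmogorov's conjecture fails on the open set of Theorem \ref{t:main}, and the strong form fails for every force in $\cG$. We emphasize that $g_{\neq}$ may be arbitrarily large in Theorem \ref{t:local}. For instance, any force with $\av g=0$ enters $\cG$ after the addition of an arbitrarily small positive multiple of $x^\perp$. The proofs use the rotational symmetry of the domain and the free boundary condition, and we make no claim for the torus or for no-slip walls.

The argument has two parts. Near the stationary flow, we run a bootstrap in which the radial component is controlled by Casimirs of the Euler equations and the non-radial component by enhanced dissipation. This gives a basin of attraction for \eqref{eq:NSe} whose size is independent of $\eps$. Far from the stationary flow, a Lyapunov functional that involves the symmetric decreasing rearrangement of $\omega$ drives every solution into that basin.

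Enhanced dissipation enters through a pseudo-spectral bound for the Euler operator linearized at $\Omega$,
\begin{equation}\label{eq:L}
Lw:=K[\Omega]\cdot\nabla w+K[w]\cdot\nabla\Omega=\pa_\theta\big(Vw-b\,(-\Delta)^{-1}w\big).
\end{equation}

\begin{proposition}\label{p:res}
Let $g\in\cG$. For every $\eta>0$ there is $C_\eta>0$ such that
\begin{equation*}
\norm{w}_{L^2}\le\eta\norm{\nabla w}_{L^2}+C_\eta\norm{(L-i\tau)w}_{H^{-1}}
\end{equation*}
for all $\tau\in\R$ and all complex-valued $w\in H^1_0(D)$ with $\av w=0$.
\end{proposition}

This bound takes the place of the semigroup estimate in \cite{CZDFM}. It yields no rate, but it survives any perturbation that is small as a map from $H^1_0$ to $H^{-1}$. Both the viscous term and the nonlinear term are of this kind.

Several ingredients are borrowed from earlier work. The link between enhanced dissipation and the absence of $H^1$ eigenfunctions is due to \cite{CKRZ}, and was applied to linearized Navier--Stokes operators in \cite{LX}. For quantitative resolvent bounds and their use near the Oseen vortex, see \cite{Wei,LWZ,Gallay}. Stability of monotone vortices by means of Casimirs and angular momentum goes back to Arnold (see \cite{AK,WP}), and the viscous evolution of such functionals is studied in \cite{GS}. Our use of rearrangements follows the parabolic symmetrization method of Bandle \cite{Bandle}; its compatibility with an incompressible drift was exploited in \cite{INRZ}.

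From now on $\norm\cdot$ is the norm of $L^2(D)$, integrals without a domain are over $D$, and $H^{-1}$ carries the norm dual to $\norm{\nabla\cdot}$. The letters $c,C$ denote positive constants that depend only on $g_0$ unless otherwise indicated. We write $z=1-|x|^2$.

The paper is organized as follows. In Section \ref{s:global} we establish the bootstrap estimates and prove Theorems \ref{t:main} and \ref{t:local}. In Section \ref{s:resolvent} we prove Proposition \ref{p:res} and construct the stationary flow.

\section{Global stability of the laminar flow}\label{s:global}

Throughout this section we work with \eqref{eq:NSe}, for which the factor $\e^{-c\nu t}$ in \eqref{eq:decay} becomes $\e^{-c\eps t}$. We recall from the standard theory \cite{Lions,Henry} that for each datum in $L^2$ there is a unique solution $\omega\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1_0)$, and that
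\[
\omega\in C((0,\infty);H^2\cap H^1_0)\cap C^1((0,\infty);L^2).
\]
This regularity justifies the computations below.

\subsection{Decomposition of the solution and proof of the main results}\label{s:decomp}

Fix $g_0\in\cG$, and let $b_0,\Omega_0,L_0$ be given by \eqref{eq:profile} and \eqref{eq:L} with $g=g_0$. We only consider $g$ in a fixed bounded $C^2$ neighborhood of $g_0$ on which $b\ge\frac12\min b_0$. In this neighborhood
\begin{equation}\label{eq:b}
c\le b\le C,\qquad |b'(r)|\le Cr,\qquad V(1)\ge c,\qquad V'(r)<0\ \text{ for }0<r\le1 .
\end{equation}
The second bound holds because $|\av g'(r)|\le Cr\norm g_{C^2}$, and the last two follow from $\Omega'=-rb$ and $\Omega(1)=0$.

For $a\in L^2$ and $h\in H^1_0$, elliptic regularity and Ladyzhenskaya's inequality give
\begin{equation}\label{eq:lady}
\begin{gathered}
\norm h_{L^4}+\norm{K[h]}_{L^\infty}\le C\norm h^{1/2}\norm{\nabla h}^{1/2},\qquad \norm{K[a]}_{L^4}\le C\norm a,\\
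\norm{K[a]h}+\norm{K[h]a}\le C\norm a\norm{\nabla h}.
\end{gathered}
\end{equation}
Conservation of angular momentum takes the form
\begin{equation}\label{eq:am}
\int a\,K[a]\cdot\nabla z=2\int\Delta\psi\,\pa_\theta\psi=0,\qquad \psi=(-\Delta)^{-1}a .
\end{equation}

The radial component of a solution of \eqref{eq:NSe} satisfies
\begin{equation}\label{eq:mean}
\pa_t\av\omega+\av{K[\omega_{\neq}]\cdot\nabla\omega_{\neq}}=\eps\big(\Delta\av\omega+\av g\big).
\end{equation}
If $\omega_{\neq}$ is negligible, this is a heat equation with equilibrium $\Omega$. The next lemma, proved in Section \ref{s:resolvent}, shows that there is an exact stationary solution close to $\Omega$.

\begin{lemma}\label{l:steady}
There is $\eps_1\in(0,1]$, depending only on $g_0$, such that for $0<\eps\le\eps_1$ equation \eqref{eq:NSe} has a stationary solution $\oo\in H^2\cap H^1_0$ with
\begin{equation}\label{eq:steady}
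\norm{\oo-\Omega}\le C\eps,\qquad \norm{\nabla(\oo-\Omega)}\le C\eps^{1/2},\qquad \norm{\oo}_{H^2}\le C .
\end{equation}
\end{lemma}

The perturbation $w=\omega-\oo$ solves
\begin{equation}\label{eq:w}
\pa_tw+K[\oo+w]\cdot\nabla w+K[w]\cdot\nabla\oo=\eps\Delta w .
\end{equation}
For a constant $\rho_0>0$ to be determined, our \emph{bootstrap assumption} on an interval $[0,t_0]$ is
\begin{enumerate}[label=(H),ref=(H)]
\item\label{H} $\norm{w(t)}\le\rho_0$ for all $t\in[0,t_0]$.
\end{enumerate}

\begin{proposition}\label{p:boot}
There exist $\delta_0,\rho_0>0$, $\eps_0\in(0,\eps_1]$ and $M\ge1$, depending only on $g_0$, with the following property. If $\norm{g-g_0}_{C^2}\le\delta_0$, $\eps\le\eps_0$ and \ref{H} holds, then for $0\le s\le t\le t_0$
\begin{enumerate}[label={\rm(B\arabic*)},ref=(B\arabic*)]
\item\label{B1} $\norm{w(t)}\le M\norm{w(s)}$,
\item\label{B2} $\eps\int_s^t\norm{\nabla w}^2\,\dd t'\le M^2\norm{w(s)}^2$.
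\end{enumerate}
\end{proposition}

We call \ref{B1} and \ref{B2} the \emph{bootstrap estimates}. They are proved in Subsection \ref{s:boot}. The following proposition, proved in Subsection \ref{s:rearr}, holds for all data and all $\eps$.

\begin{proposition}\label{p:absorb}
Let $g_0$ be as in Theorem \ref{t:main}, and let $\gamma:=\norm{g-g_0}\le1$. For every $\eps>0$, every solution of \eqref{eq:NSe} satisfies, for $t\ge0$,
\begin{align}
\norm{\omega(t)-\Omega_0}^2&\le C\e^{-c\eps t}\norm{\omega(0)-\Omega_0}^2+C\gamma,\label{eq:abs1}\\
\eps\int_0^t\norm{\nabla(\omega-\Omega_0)}^2\,\dd t'&\le C\norm{\omega(0)-\Omega_0}^2+C\gamma\eps t .\label{eq:abs2}
\end{align}
\end{proposition}

Taking these three statements for granted, we prove the theorems.

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $\delta=\delta_0$, $\nu_0=\eps_0^{1/2}$, $\rho=\rho_0/(2M)$ and $\omega^\nu=\nu^{-1}\oo$. Suppose that $\norm{w(0)}\le\rho$. As long as \ref{H} holds, \ref{B1} gives $\norm{w(t)}\le\rho_0/2$. By continuity, \ref{H} holds for every $t_0$. Then \ref{B1}, \ref{B2} and Poincar\'e's inequality yield
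\[
(t-s)\norm{w(t)}^2\le M^2\int_s^t\norm w^2\,\dd t'\le C\eps^{-1}\norm{w(s)}^2 .
\]
Hence $\norm w$ is at least halved over every time interval of length $4C\eps^{-1}$. Together with \ref{B1}, this gives
\begin{equation}\label{eq:locdecay}
\norm{w(t)}\le C\e^{-c\eps t}\norm{w(0)},\qquad t\ge0 .
\end{equation}
The theorem follows from \eqref{eq:steady} and \eqref{eq:locdecay} by undoing the rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Note that $g_0\in\cG$. We take $\delta\le\delta_0$ so small that $\gamma\le1$, and we will decrease it twice more. For $\eps\le\eps_0$, let $\oo$ be given by Lemma \ref{l:steady}. For $\eps>\eps_0$, let $\oo$ be any stationary solution. One exists by the Leray--Schauder theorem and the a priori bound $\norm{\nabla\oo}\le C\norm g$. In both cases, applying \eqref{eq:abs2} to $\oo$ and letting $t\to\infty$, we find
\begin{equation}\label{eq:close}
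\norm{\nabla(\oo-\Omega_0)}\le C\gamma^{1/2}.
\end{equation}

We claim that \eqref{eq:locdecay} holds for every $\eps>0$, provided that $\norm{w(0)}\le\rho':=\min\{\rho,1\}$. Only the case $\eps>\eps_0$ remains to be treated. In this case we use the time variable $s=\eps t$. Let $\Omega_0+\widetilde w$ be the solution of \eqref{eq:NSe} with force $g_0$ and with $\widetilde w(0)=w(0)$. Proposition \ref{p:absorb} with $\gamma=0$ gives
\begin{equation}\label{eq:wt}
\norm{\widetilde w(s)}\le C\e^{-cs}\norm{w(0)},\qquad \int_0^\infty\norm{\nabla\widetilde w}^2\,\dd s\le C\norm{w(0)}^2 .
\end{equation}
Fix $s_0$, depending only on $g_0$, such that $\norm{\widetilde w(s_0)}\le\frac14\norm{w(0)}$. The difference $d=w-\widetilde w$ solves
\[
\eps(\pa_sd-\Delta d)+K[\oo+w]\cdot\nabla d+K[d]\cdot\nabla(\oo+\widetilde w)+K[\oo-\Omega_0]\cdot\nabla\widetilde w+K[\widetilde w]\cdot\nabla(\oo-\Omega_0)=0 .
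\]
We test with $d$, integrate by parts, and use \eqref{eq:lady} and \eqref{eq:close}:
\[
\frac12\frac{\dd}{\dd s}\norm d^2+\norm{\nabla d}^2\le C\eps_0^{-1}\norm{\nabla d}\Big(\norm d\big(1+\norm{\nabla\widetilde w}\big)+\gamma^{1/2}\norm{\nabla\widetilde w}\Big).
\]
Recall that $\eps_0$ depends only on $g_0$. Gronwall's inequality and \eqref{eq:wt} therefore give $\norm{d(s)}\le C\gamma^{1/2}\norm{w(0)}$ on $[0,s_0]$. If $\delta$ is small, we conclude that $\norm{w(s)}\le C\norm{w(0)}$ on $[0,s_0]$ and that $\norm{w(s_0)}\le\frac12\norm{w(0)}$. The claim follows by iteration.

Now let $\omega$ be an arbitrary solution. By \eqref{eq:abs1} and \eqref{eq:close}, after decreasing $\delta$ once more,
\[
\norm{w(t)}\le C\e^{-c\eps t}\norm{w(0)}+\rho'/2 .
\]
Hence there is a first time $t_1<\infty$ at which $\norm{w(t_1)}\le\rho'$. For $t<t_1$ the last term is at most $\frac12\norm{w(t)}$, so that $\norm{w(t)}\le2C\e^{-c\eps t}\norm{w(0)}$ on $[0,t_1]$. From $t_1$ on, the claim applies. This proves \eqref{eq:decay}, which also implies that the stationary solution is unique.
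\end{proof}

\subsection{Bootstrap estimates}\label{s:boot}

In this subsection $\eps\le\eps_1$, and $\oo$ is given by Lemma \ref{l:steady}. Let $\sigma=\Delta\oo+g=g_{\neq}+\Delta(\oo-\Omega)$. By stationarity and \eqref{eq:steady},
\begin{equation}\label{eq:sigma}
\eps\sigma=K[\oo]\cdot\nabla\oo,\qquad \norm\sigma\le C,\qquad \norm{\sigma-g_{\neq}}_{H^{-1}}\le C\eps^{1/2},
\end{equation}
and \eqref{eq:NSe} can be written as
\begin{equation}\label{eq:om}
\pa_t\omega=-K[\omega]\cdot\nabla\omega+\eps\sigma+\eps\Delta w .
\end{equation}

The quadratic term in \eqref{eq:mean} carries no factor of $\eps$, so it cannot be treated as a perturbation on the time scale $\eps^{-1}$. We avoid it by measuring the solution with Casimirs, on which transport has no effect. Given a smooth radial function $\varphi$ on $\overline D$ that vanishes on $\pa D$, define $\Theta=\Theta_\varphi\in C^2(\R)$ by
\[
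\Theta(0)=\Theta'(0)=0,\qquad \Theta''(\Omega(r))=-\frac{\varphi'(r)}{r\,b(r)},
\]
with $\Theta''$ constant on each of the two half-lines outside $[0,\Omega(0)]$. Then $\Theta'(\Omega)=\varphi$. By \eqref{eq:b}, the derivative of $\varphi'/(rb)$ is $O(r)$, while $|\Omega'|\ge cr$. Hence $\Theta''$ is bounded and Lipschitz, with bounds that depend only on $\varphi$ and $g_0$.

We first take $\varphi=z$ and write $\Phi=\Theta_z$. Since $\Phi''(\Omega)=2/b$, we have $c\le\Phi''\le C$ on $\R$. The functional
\[
J=\int\big(\Phi(\omega)-\Phi(\oo)-\Phi'(\oo)w\big)
\]
therefore satisfies $c\norm w^2\le J\le C\norm w^2$.

\begin{lemma}\label{l:J}
There are $c_1,C_1>0$, depending only on $g_0$, such that
\[
\ddt J\le-c_1\eps\norm{\nabla w}^2+C_1\eps\norm w^2 .
\]
\end{lemma}

\begin{proof}
Let $h=\Phi'(\oo)$, so that $\ddt J=\int(\Phi'(\omega)-h)\pa_t\omega$. We consider the three terms of \eqref{eq:om} in turn. Since $\int K[\omega]\cdot\nabla\Phi(\omega)=\int K[\omega]\cdot\nabla\Phi(\oo)=0$,
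\[
-\int(\Phi'(\omega)-h)\,K[\omega]\cdot\nabla\omega=\int h\,K[\omega]\cdot\nabla w=-\int w\,K[\omega]\cdot\nabla h .
\]
Next, write $\Phi'(\omega)-h=\Phi''(\oo)w+\varrho$, where $|\varrho|\le Cw^2$. By \eqref{eq:sigma},
\[
\eps\int(\Phi'(\omega)-h)\sigma=\int w\,K[\oo]\cdot\nabla h+\eps\int\varrho\,\sigma .
\]
We add these identities, use \eqref{eq:am} to replace $h$ by $h-z$, and integrate by parts. The result is
\[
\ddt J=\int(h-z)\,K[w]\cdot\nabla w+\eps\int\varrho\,\sigma-\eps\int\Phi''(\omega)|\nabla w|^2-\eps\int\big(\Phi''(\omega)-\Phi''(\oo)\big)\nabla\oo\cdot\nabla w .
\]
By \eqref{eq:steady} we have $\norm{h-z}\le C\norm{\oo-\Omega}\le C\eps$ and $\norm{\nabla\oo}_{L^4}\le C$. In view of \eqref{eq:lady}, the first and the last integral contribute at most $C\eps\norm w^{1/2}\norm{\nabla w}^{3/2}$, and the second at most $C\eps\norm w\norm{\nabla w}$. The lemma follows from Young's inequality.
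\end{proof}

It remains to absorb the term $C_1\eps\norm w^2$, and we begin with its radial part. Let $\varphi_j$, $j\ge1$, be the $L^2$-normalized radial Dirichlet eigenfunctions of $-\Delta$, with increasing eigenvalues $\lambda_j$. Set
\[
a_j=\int w\varphi_j,\qquad I_j=\int\big(\Theta_{\varphi_j}(\omega)-\Theta_{\varphi_j}(\oo)\big).
\]

\begin{lemma}\label{l:I}
Whenever $\norm w\le1$, we have $|I_j|\le C\norm w$ and
\[
\frac12\ddt I_j^2\le-\eps\lambda_ja_j^2+C\eps\Big(\norm w\norm{w_{\neq}}+\big(\norm w+\eps^{1/2}\big)\norm{\nabla w}^2\Big),
\]
where $C$ depends only on $j$ and $g_0$.
\end{lemma}

\begin{proof}
We drop the index $j$. Taylor's formula and the bound $\norm{\Theta'(\oo)-\varphi}\le C\eps$ give
\begin{equation}\label{eq:Ia}
|I-a|\le C\big(\norm w+\eps\big)\norm w,
\end{equation}
and in particular $|I|\le C\norm w$. The first identity in \eqref{eq:sigma} implies $\int\Theta'(\oo)\sigma=0$. Hence, by \eqref{eq:om},
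\[
\frac1\eps\ddt I=-\lambda a-\int\nabla\big(\Theta'(\omega)-\Theta'(\Omega)\big)\cdot\nabla w+\int\big(\Theta'(\omega)-\Theta'(\oo)\big)\sigma .
\]
Since $\Theta''$ is bounded and Lipschitz and $\nabla\Omega$ is bounded,
\[
\norm{\nabla(\Theta'(\omega)-\Theta'(\Omega))}\le C\norm{\nabla(\omega-\Omega)}\le C\big(\norm{\nabla w}+\eps^{1/2}\big).
\]
In the last integral we use
\[
|\Theta'(\omega)-\Theta'(\oo)-\Theta''(\Omega)w|\le C|w|\big(|w|+|\oo-\Omega|\big).
\]
The right-hand side has $L^2$ norm at most $C\norm{\nabla w}(\norm{\nabla w}+\eps^{1/2})$. Finally, $\Theta''(\Omega)$ is radial and Lipschitz, so \eqref{eq:sigma} gives
\[
\Big|\int\Theta''(\Omega)w\,\sigma\Big|\le\Big|\int\Theta''(\Omega)\,w_{\neq}\,g_{\neq}\Big|+C\eps^{1/2}\norm{\nabla w}\le C\norm{w_{\neq}}+C\eps^{1/2}\norm{\nabla w}.
\]
Altogether,
\[
\Big|\ddt I+\eps\lambda a\Big|\le C\eps\big(\norm{w_{\neq}}+\norm{\nabla w}^2+\eps^{1/2}\norm{\nabla w}\big).
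\]
We conclude by multiplying by $I$ and using \eqref{eq:Ia} and Poincar\'e's inequality.
\end{proof}

The non-radial part is where enhanced dissipation is needed. The next lemma says that it is small compared with the dissipation, at the nonlinear level and over time intervals of any length.

\begin{lemma}\label{l:ED}
For every $\eta>0$ there exist $\kappa_\eta,A_\eta>0$, depending only on $\eta$ and $g_0$, with the following property. If \ref{H} holds and $\eps+\rho_0+\norm{g-g_0}_{C^2}\le\kappa_\eta$, then for $0\le s\le t\le t_0$
\[
\int_s^t\norm{w_{\neq}}^2\,\dd t'\le8\eta^2\int_s^t\norm{\nabla w}^2\,\dd t'+A_\eta\sup_{[s,t]}\norm w^2 .
\]
\end{lemma}

\begin{proof}
Equation \eqref{eq:w} reads $\pa_tw+L_0w=R$, with
\[
R=\eps\Delta w-\dv\big(K[\oo-\Omega_0+w]\,w+K[w]\,(\oo-\Omega_0)\big).
\]
By \eqref{eq:lady}, \eqref{eq:steady} and \ref{H}, we have $\norm R_{H^{-1}}\le C\kappa_\eta\norm{\nabla w}$. Let $\zeta$ be the function equal to $\min\{1,t'-s,t-t'\}$ for $t'\in[s,t]$ and to zero elsewhere, and let $W=\zeta w_{\neq}$. The projection $w\mapsto w_{\neq}$ commutes with $L_0$ and is a contraction on $L^2$, $H^1_0$ and $H^{-1}$. Therefore
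\[
\pa_tW+L_0W=\zeta R_{\neq}+\zeta'w_{\neq}\quad\text{on }\R .
\]
Put $X^2=\int_s^t\norm{\nabla w}^2\dd t'$ and $S=\sup_{[s,t]}\norm w$. We take the Fourier transform in time, apply Proposition \ref{p:res} to $L_0$ at each frequency, and use Plancherel's theorem. Since $\{\zeta<1\}\cap[s,t]$ has measure at most $2$, we get
\[
\norm{w_{\neq}}_{L^2(s,t;L^2)}\le\norm W_{L^2(\R;L^2)}+\sqrt2\,S\le\eta X+CC_\eta(\kappa_\eta X+S)+\sqrt2\,S .
\]
It suffices to choose $\kappa_\eta$ with $CC_\eta\kappa_\eta\le\eta$ and to square.
\end{proof}

We can now close the bootstrap.

\begin{proof}[Proof of Proposition \ref{p:boot}]
Fix $N$ such that $C_1\le c_1\lambda_{N+1}/4$, and define
\[
\cF=J+\sum_{j=1}^N\frac{C_1}{2\lambda_j}I_j^2 .
\]
We require $\rho_0\le1$. Under \ref{H} we then have $M_0^{-1}\norm w^2\le\cF\le M_0\norm w^2$, where $M_0\ge1$ depends only on $g_0$. Expanding $\av w$ in the basis $(\varphi_j)$ gives
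\[
\norm w^2\le\norm{w_{\neq}}^2+\sum_{j=1}^Na_j^2+\lambda_{N+1}^{-1}\norm{\nabla w}^2 .
\]
When we combine Lemmas \ref{l:J} and \ref{l:I}, the terms $a_j^2$ cancel, and we are left with
\[
\ddt\cF\le-\frac34c_1\eps\norm{\nabla w}^2+C_1\eps\norm{w_{\neq}}^2+C\eps\Big(\norm w\norm{w_{\neq}}+(\rho_0+\eps^{1/2})\norm{\nabla w}^2\Big).
\]
If $\rho_0$ and $\eps_0$ are small, the inequalities of Young and Poincar\'e yield
\begin{equation}\label{eq:F}
\ddt\cF\le-\frac12c_1\eps\norm{\nabla w}^2+C_2\eps\norm{w_{\neq}}^2,
\end{equation}
where $C_2$ depends only on $g_0$.

Now fix $\eta$ by $32C_2\eta^2=c_1$, and require in addition that $\eps_0+\rho_0+\delta_0\le\kappa_\eta$ and $2M_0C_2A_\eta\eps_0\le1$. Let $S=\sup_{[s,t]}\norm w$. Integrating \eqref{eq:F} and applying Lemma \ref{l:ED}, we obtain for every $t'\in[s,t]$
\[
\frac1{M_0}\norm{w(t')}^2+\frac{c_1\eps}4\int_s^{t'}\norm{\nabla w}^2\le M_0\norm{w(s)}^2+\frac{S^2}{2M_0}.
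\]
Taking the supremum over $t'$ gives $S^2\le2M_0^2\norm{w(s)}^2$, which is \ref{B1}. Inserting this bound on the right-hand side gives \ref{B2}.
\end{proof}

\subsection{A global Lyapunov functional}\label{s:rearr}

It remains to prove Proposition \ref{p:absorb}. For $a\in L^2(D)$, let $a^*$ be the symmetric decreasing rearrangement of $|a|$ on $D$. We use the following classical facts, in which $\e^{s\Delta}$ is the Dirichlet heat semigroup of $D$.
\begin{enumerate}[label=(R\arabic*),ref=(R\arabic*)]
\item\label{R1} For $a,h\in L^2$ we have $\norm{a^*}=\norm a$ and $\norm{a^*-h^*}\le\norm{a-h}$. Moreover, $\int a^*h^*$ is the supremum of $\int|a|\,k$ over all $k\ge0$ with $k^*=h^*$.
\item\label{R2} If $a\in H^1_0$, then $a^*\in H^1_0$ and $\norm{\nabla a^*}\le\norm{\nabla a}$.
\item\label{R3} For nonnegative $a,h\in L^2$ and $s>0$ we have $\int h\,\e^{s\Delta}a\le\int h^*\e^{s\Delta}a^*$.
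\end{enumerate}
For \ref{R1} and \ref{R2}, see \cite{BS,LL}. Property \ref{R3} is the inequality of Brascamp, Lieb and Luttinger \cite{BLL}, applied to the product formula that expresses $\e^{s\Delta}$ in terms of the Gaussian kernel and the indicator function of $D$; see also \cite{Bandle}.

\begin{lemma}\label{l:sym}
Let $\varphi\in H^2\cap H^1_0$ be radial, nonnegative and nonincreasing. For every solution of \eqref{eq:NSe}, the function $t\mapsto\int\omega^*\varphi$ is locally Lipschitz on $(0,\infty)$, and almost everywhere
\[
\ddt\int\omega^*\varphi\le\eps\int\big(\omega^*\Delta\varphi+g^*\varphi\big).
\]
\end{lemma}

\begin{proof}
By \ref{R1}, $H(a)=\int a^*\varphi$ is a continuous seminorm on $L^2$, which gives the Lipschitz property. Fix $t>0$, and write $\omega=\omega(t)$ and $u=K[\omega(t)]$. The field $u$ belongs to $C^1(\overline D)$, is divergence free, and is tangent to $\pa D$. Its flow $X_\tau$ therefore preserves area in $D$. As $\tau\downarrow0$ we have, in $L^2$,
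\[
\omega\circ X_{-\tau}=\omega-\tau u\cdot\nabla\omega+o(\tau),\qquad \e^{\eps\tau\Delta}\omega=\omega+\eps\tau\Delta\omega+o(\tau).
\]
Comparing with \eqref{eq:NSe}, we find
\[
\omega(t+\tau)=\e^{\eps\tau\Delta}(\omega\circ X_{-\tau})+\eps\tau g+o(\tau).
\]
Now $(\omega\circ X_{-\tau})^*=\omega^*$, and $|\e^{s\Delta}a|\le\e^{s\Delta}|a|$. Hence \ref{R1} and \ref{R3} give
\[
H\big(\e^{\eps\tau\Delta}(\omega\circ X_{-\tau})\big)\le\int\omega^*\,\e^{\eps\tau\Delta}\varphi=H(\omega)+\eps\tau\int\omega^*\Delta\varphi+o(\tau).
\]
The conclusion follows from the subadditivity of $H$.
\end{proof}

The lemma bounds the concentration of $\omega$ from above. The balance of angular momentum, which is an exact identity, supplies the matching bound from below.

\begin{proof}[Proof of Proposition \ref{p:absorb}]
Let $\kappa=\frac12\max b_0$ and $\varphi=\kappa z-\Omega_0$. Then $\varphi(1)=0$ and $\varphi'=r(b_0-2\kappa)\le0$, so Lemma \ref{l:sym} applies to $\varphi$. Moreover, $\Delta\varphi=g_0-4\kappa$. Define
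\begin{equation}\label{eq:E}
\cE=\frac12\norm{\omega-\Omega_0}^2+\int(\omega^*-\omega)\varphi=\frac12\norm\omega^2+\int\omega^*\varphi-\kappa\int\omega z+\frac12\norm{\Omega_0}^2 .
\end{equation}

We first show that $\cE$ is comparable to $\norm{\omega-\Omega_0}^2$. By \ref{R1}, $\int(\omega^*-\omega)h\ge0$ for every radial, nonnegative and nonincreasing $h$. This applies to $h=\varphi$. It also applies to $h=\Lambda\Omega_0-\varphi$ with $\Lambda=2\kappa/\min b_0$. Since $\norm{\omega^*}=\norm\omega$, we deduce
\[
0\le\int(\omega^*-\omega)\varphi\le\Lambda\int(\omega^*-\omega)\Omega_0=\frac\Lambda2\Big(\norm{\omega-\Omega_0}^2-\norm{\omega^*-\Omega_0}^2\Big).
\]
Consequently,
\begin{equation}\label{eq:Eequiv}
\frac12\norm{\omega-\Omega_0}^2\le\cE\le\frac{1+\Lambda}2\norm{\omega-\Omega_0}^2 .
\end{equation}

Next we differentiate the second expression in \eqref{eq:E}. The enstrophy balance and \eqref{eq:am} give
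\[
\frac12\ddt\norm\omega^2=\eps\Big(-\norm{\nabla\omega}^2+\int g\omega\Big),\qquad \ddt\int\omega z=\eps\Big(-4\int\omega+\int gz\Big).
\]
Together with Lemma \ref{l:sym}, these yield
\[
\frac1\eps\ddt\cE\le-\norm{\nabla\omega}^2+\int g\omega+\int g_0\omega^*-4\kappa\int(\omega^*-\omega)+\int g^*\varphi-\kappa\int gz .
\]
We have $\int(\omega^*-\omega)\ge0$. Since $g_0^*=g_0$, property \ref{R1} shows that replacing $g$ and $g^*$ by $g_0$ produces an error of at most $C\gamma(1+\norm{\omega-\Omega_0})$. Also, $\int g_0(\varphi-\kappa z)=-\norm{\nabla\Omega_0}^2$, and $\int g_0h=\int\nabla\Omega_0\cdot\nabla h$ for $h\in H^1_0$. The terms that remain are
\begin{align*}
&-\norm{\nabla\omega}^2+\int g_0\omega+\int g_0\omega^*-\norm{\nabla\Omega_0}^2\\
&\qquad=-\frac12\norm{\nabla(\omega-\Omega_0)}^2-\frac12\norm{\nabla(\omega^*-\Omega_0)}^2-\frac12\Big(\norm{\nabla\omega}^2-\norm{\nabla\omega^*}^2\Big).
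\end{align*}
By \ref{R2}, the last two terms on the right are nonpositive. Using $\gamma\le1$ and the inequalities of Young and Poincar\'e, we arrive at
\[
\ddt\cE\le-\frac\eps4\norm{\nabla(\omega-\Omega_0)}^2+C\eps\gamma .
\]
In view of \eqref{eq:Eequiv}, this implies both \eqref{eq:abs1} and \eqref{eq:abs2}.
\end{proof}

\section{Resolvent estimates}\label{s:resolvent}

In this section we prove Proposition \ref{p:res} and Lemma \ref{l:steady}. Functions are allowed to be complex-valued, and $\psi=(-\Delta)^{-1}w$. By \eqref{eq:L}, the operator $L$ preserves each angular Fourier mode. If $w=w_m(r)\e^{im\theta}$, then
\begin{equation}\label{eq:q}
\int Lw\,\frac{\overline w}b=im\Big(\int\frac Vb|w|^2-\norm{\nabla\psi}^2\Big).
\end{equation}
We first show that the transport term dominates the nonlocal one.

\begin{lemma}\label{l:hardy}
Let $g\in\cG$. If $w\in L^2$ and $\av w=0$, then
\[
\norm{\nabla\psi}^2\le\int\frac{V-V(1)}b\,|w|^2 .
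\]
\end{lemma}

\begin{proof}
The function $y(r)=r(V(r)-V(1))$ is positive on $(0,1)$. Differentiating the identity $(r^2V)'=r\Omega$, we find
\[
-y''-\frac{y'}r+\frac y{r^2}=rb=\frac b{V-V(1)}\,y .
\]
For $\xi\in C_c^\infty(0,1)$, an integration by parts then gives
\[
\int_0^1\Big(|\xi'|^2+\frac{|\xi|^2}{r^2}-\frac{b\,|\xi|^2}{V-V(1)}\Big)r\,\dd r=\int_0^1y^2\,\Big|\Big(\frac\xi y\Big)'\Big|^2r\,\dd r\ge0 .
\]
By density and Fatou's lemma, the resulting inequality applies to each Fourier coefficient $\psi_m$ with $m\ne0$. Summing over $m$, we get $\int b|\psi|^2/(V-V(1))\le\norm{\nabla\psi}^2$. The lemma follows by applying the Cauchy--Schwarz inequality to $\norm{\nabla\psi}^2=\int w\overline\psi$.
\end{proof}

\begin{lemma}\label{l:noeig}
Let $g\in\cG$ and $\tau\in\R$. If $w\in H^1_0$ satisfies $\av w=0$ and $Lw=i\tau w$, then $w=0$.
\end{lemma}

\begin{proof}
We may assume that $w=w_m(r)\e^{im\theta}$ with $m\neq0$. Then $w_m$ is continuous on $(0,1]$ with $w_m(1)=0$, and $\psi_m\in C^2((0,1])$. With $\mu=\tau/m$, the equation reads
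\begin{equation}\label{eq:ray}
(V-\mu)w_m=b\,\psi_m,
\end{equation}
and it implies $\int(V-\mu)|w|^2/b=\norm{\nabla\psi}^2$. If $\mu\ge V(0)$, the left-hand side of this identity is nonpositive, and so $w=0$. If $\mu<V(1)$, the same conclusion follows from Lemma \ref{l:hardy}.

Otherwise $\mu=V(r_0)$ for a unique $r_0\in(0,1]$, and \eqref{eq:ray} gives $\psi_m(r_0)=0$. We claim that also $\psi_m'(r_0)=0$. If $r_0<1$, then $\psi$ vanishes on the boundary of the annulus $A=\{r_0<r<1\}$, and
\[
\int_A|\nabla\psi|^2=\int_A\frac{V-\mu}b|w|^2\le0 .
\]
Thus $\psi=0$ in $A$, and the claim holds. If $r_0=1$, then \eqref{eq:ray} gives $0=w_m(1)=b(1)\psi_m'(1)/V'(1)$, and the claim holds again.

On $(0,r_0)$ we have
\begin{equation}\label{eq:ode}
\psi_m''=-\frac{\psi_m'}r+\frac{m^2}{r^2}\psi_m-\frac b{V-\mu}\psi_m .
\end{equation}
Let $P$ be the maximum of $|\psi_m'|$ on $[r_0-\ell,r_0]$, where $0<\ell\le r_0/2$. On this interval $|\psi_m(r)|\le P|r-r_0|$, and $V'$ is bounded away from zero. Hence $|\psi_m''|\le C'P$ with $C'$ independent of $\ell$, and so $P\le C'\ell P$. For small $\ell$ this forces $P=0$. By uniqueness for \eqref{eq:ode}, $\psi_m=0$ on $(0,r_0)$ as well.
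\end{proof}

\begin{remark}
The boundary condition is essential in Lemma \ref{l:noeig}. The function $\Omega'(r)\e^{i\theta}$ is an eigenfunction of $L$ with $\tau=V(1)$. It belongs to $H^1$, but it does not vanish on $\pa D$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{p:res}]
Suppose that the statement fails for some $\eta>0$. Then there are $\tau_n\in\R$ and $w_n\in H^1_0$ such that
\[
\av{w_n}=0,\qquad \norm{w_n}=1,\qquad \norm{\nabla w_n}\le\eta^{-1},\qquad \norm{(L-i\tau_n)w_n}_{H^{-1}}\to0 .
\]
Since $L$ is bounded from $H^1_0$ to $L^2$, pairing with $w_n$ shows that $(\tau_n)$ is bounded. Along a subsequence, $\tau_n\to\tau$, and $w_n\to w$ weakly in $H^1_0$ and strongly in $L^2$. The limit satisfies $\norm w=1$, $\av w=0$ and $Lw=i\tau w$. This contradicts Lemma \ref{l:noeig}.
\end{proof}

We now turn to the stationary problem. Here $g$ ranges over the neighborhood of $g_0$ fixed in Subsection \ref{s:decomp}, and we use the norm
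\[
\norm\chi_\eps=\norm\chi+\eps\norm{\Delta\chi}\qquad\text{on }H^2\cap H^1_0 .
\]

\begin{lemma}\label{l:inv}
If $\eps$ is small enough, depending only on $g_0$, then for each $F\in L^2$ with $\av F=0$ there is a unique $\chi\in H^2\cap H^1_0$ with $\av\chi=0$ and $L\chi-\eps\Delta\chi=F$. It satisfies $\norm\chi_\eps\le C\norm F$.
\end{lemma}

\begin{proof}
The operator $L$ is compact from $H^2\cap H^1_0$ to $L^2$. By the Fredholm alternative, it is enough to prove the estimate, and we may do so for a single mode $m\neq0$. We multiply the equation by $\overline\chi/b$ and integrate. By \eqref{eq:q}, the real part gives
\[
\eps\norm{\nabla\chi}^2\le C\norm F\norm\chi+C\eps\norm\chi^2,
\]
and therefore $\eps\norm{\nabla\chi}\le C\eps^{1/2}(\norm F+\norm\chi)$. By \eqref{eq:q} and Lemma \ref{l:hardy}, the imaginary part gives
\[
|m|\,V(1)\int\frac{|\chi|^2}b\le C\norm F\norm\chi+C\eps\norm{\nabla\chi}\norm\chi .
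\]
For small $\eps$ we conclude from \eqref{eq:b} that $|m|\norm\chi\le C\norm F$. Then $\norm{L\chi}\le C\norm F$, and the equation yields $\eps\norm{\Delta\chi}\le C\norm F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:steady}]
Let $Q(\chi)=K[\chi]\cdot\nabla\chi$. The function $\Omega+\eps\chi$ is a stationary solution of \eqref{eq:NSe} if and only if $L\chi-\eps\Delta\chi=g_{\neq}-\eps Q(\chi)$. Since $\av{L\chi}=0$ and $\av{Q(\chi)}=\av{Q(\chi_{\neq})}$, this equation is equivalent to the system
\[
(L-\eps\Delta)\chi_{\neq}=g_{\neq}-\eps Q(\chi)_{\neq},\qquad \Delta\av\chi=\av{Q(\chi_{\neq})}.
\]
Given a real-valued $\chi\in H^2\cap H^1_0$, we define $\widetilde\chi=T\chi$ by solving successively
\[
(L-\eps\Delta)\widetilde\chi_{\neq}=g_{\neq}-\eps Q(\chi)_{\neq},\qquad \Delta\av{\widetilde\chi}=\av{Q(\widetilde\chi_{\neq})},
\]
with Dirichlet boundary conditions. Interpolation gives $\norm{\nabla\chi}\le\eps^{-1/2}\norm\chi_\eps$, so \eqref{eq:lady} implies
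\[
\eps\norm{Q(\chi)}\le C\eps\norm\chi^{1/2}\norm{\nabla\chi}^{3/2}\le C\eps^{1/4}\norm\chi_\eps^2 .
\]
Moreover, for $h\in H^2\cap H^1_0$,
\[
\Big|\int Q(\chi)h\Big|\le\norm\chi\norm{K[\chi]}_{L^4}\norm{\nabla h}_{L^4}\le C\norm\chi^2\norm{\Delta h},
\]
so that $\norm{\Delta^{-1}Q(\chi)}\le C\norm\chi^2$. These two bounds and Lemma \ref{l:inv} give
\[
\norm{\widetilde\chi_{\neq}}_\eps\le C_3\big(1+\eps^{1/4}\norm\chi_\eps^2\big),\qquad \norm{\av{\widetilde\chi}}_\eps\le C_3\norm{\widetilde\chi_{\neq}}_\eps^2,
\]
where $C_3$ depends only on $g_0$. Let $R_0=2C_3+4C_3^3$. If $\eps^{1/4}R_0^2\le1$, then $T$ maps the ball $\{\norm\chi_\eps\le R_0\}$ into itself. The map $Q$ is continuous and compact from $H^2\cap H^1_0$ to $L^2$, so $T$ is continuous and compact. Schauder's theorem provides a fixed point $\chi$. The function $\oo=\Omega+\eps\chi$ is stationary, and \eqref{eq:steady} follows from $\norm\chi_\eps\le R_0$.
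\end{proof}

\end{document}
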